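\documentclass{article}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[english]{babel}

\renewcommand{\S}{\mathbb{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rema}{Remark}
\newtheorem{question}{Question}
\newtheorem{defin}{Definition}

\title{Analytic codimension one foliations on manifolds without finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that closed $n$-manifolds with a real-analytic codimension one foliation and no nontrivial finite cover exist exactly when $n\geq 5$. The examples come from a finitely presented group without finite quotients that acts faithfully and analytically on every sphere except $\S^2$.
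\end{abstract}

\section{Introduction}

Smooth foliations of codimension one impose no condition on a closed manifold beyond the vanishing of its Euler characteristic \cite{Thurston}. Real-analytic ones do: by a theorem of Haefliger \cite{Haefliger}, a closed manifold that carries one has infinite fundamental group. Which manifolds and groups actually occur is not known; see \cite[Section 8]{NY} for recent problems on analytic foliations.

It is natural to ask whether the infinite group in Haefliger's theorem can always be detected by finite covers. One cannot hope for a finite cover with positive first Betti number, as the suspension of the projective action of $\SL_2(\Z[1/6])$ shows. That example still has many finite covers, which leaves the following question.

\begin{question}\label{q.cover}
Does every closed manifold with a real-analytic codimension one foliation have a nontrivial connected finite cover?
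\end{question}

The question belongs to the general problem of deciding which properties of linear groups persist in groups of diffeomorphisms; see \cite[Section 13]{Fisher} and \cite[Section 11]{Navas-list}. Finitely generated linear groups are residually finite \cite{Malcev}. In the $C^\infty$ category nothing of the sort survives, since Thompson's finitely presented simple group $T$ acts smoothly on the circle \cite{GS}. But $T$ has no nontrivial analytic action on the circle \cite{Navas-book}, and near a fixed point analytic groups do behave like linear ones: finitely generated groups of analytic germs are residually finite \cite[Theorem 4.4]{CD}.

For Question \ref{q.cover} finite generation is not enough. The fundamental group of a closed manifold is finitely presented, and a finitely presented group that maps onto a group without finite quotients may have many finite quotients of its own. So the algebraic question to ask is this one.

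\begin{question}\label{q.group}
Does every nontrivial finitely presented group of real-analytic diffeomorphisms of the circle have a nontrivial finite quotient?
\end{question}

We answer both questions in the negative, and we determine the dimensions in which Question \ref{q.cover} has a negative answer. To our knowledge no example was known for either question.

The closest earlier result is Deligne's theorem \cite{Deligne} that certain central extensions of arithmetic groups are not residually finite; see also \cite{Hill}. Proposition \ref{prop.hidden} below is an instance of his phenomenon. Such extensions keep all their congruence quotients. Removing the remaining quotients by an amalgamation, in which each factor destroys the finite quotients of the other, is an idea that goes back to Higman \cite{Higman} and was developed by Wise \cite{Wise} and Bridson \cite{Bridson}. Those amalgams are formed over infinite subgroups. This is an obstacle in the analytic category, where actions of infinite groups are very hard to match exactly.

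Our contribution is an amalgam of this kind over a \emph{finite} cyclic group. The two factors then need to share only one periodic rotation. That rotation has a large analytic centralizer, which we use to make the action faithful.

\section{Statement of the results and plan of the proof}

\subsection{Notation and quoted results}\label{sec.notation}

Manifolds and covers are connected. We write $\S^n$ for the unit sphere of $\R^{n+1}$ and $\Diff^\omega(\S^n)$ for its group of real-analytic diffeomorphisms.

\begin{defin}
An element of a group $H$ is \emph{hidden} if every homomorphism from $H$ to a finite group sends it to $1$. We say that $H$ \emph{has no finite quotients} if all its elements are hidden.
\end{defin}

Hidden elements form a normal subgroup, and homomorphisms send hidden elements to hidden elements. By Malcev's theorem \cite{Malcev}, a hidden element of a finitely generated group lies in the kernel of every finite-dimensional linear representation.

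Let $p:L\to\SL_2(\R)$ be the universal covering group. Let $(\tau_t)_{t\in\R}$ be the one-parameter subgroup of $L$ with
$$p(\tau_t)=\begin{pmatrix}\cos\pi t&\sin\pi t\\-\sin\pi t&\cos\pi t\end{pmatrix}.$$
The center of $L$ is generated by $\tau_1$ and the kernel of $p$ by $\tau_2$. We put
$$\Lambda=\SL_2(\Z[1/6]),\qquad \wt\Lambda=p^{-1}(\Lambda),$$
and we name some elements of $\Lambda$, with $r\in\Z[1/6]$:
$$u_+(r)=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad
u_-(r)=\begin{pmatrix}1&0\\r&1\end{pmatrix},\qquad
d=\begin{pmatrix}2&0\\0&1/2\end{pmatrix},$$
$$J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}=p(\tau_{1/2}),\qquad
\sigma=J^{-1}u_+(1)=\begin{pmatrix}0&-1\\1&1\end{pmatrix}.$$
The ring $\Z[1/6]$ is Euclidean, so the matrices $u_\pm(r)$ generate $\Lambda$. We use three published theorems about $\Lambda$ and its quotients.

\begin{itemize}
\item[(F1)] The group $\Lambda$ is finitely presented \cite{BS}.
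\item[(F2)] (Congruence subgroup property \cite{Serre}.) Every homomorphism from $\Lambda$ to a finite group factors through the reduction $\Lambda\to\SL_2(\Z/m)$ for some $m$ prime to $6$.
\item[(F3)] If $4$ does not divide $m$, the Schur multiplier of $\SL_2(\Z/m)$ is trivial \cite{Beyl}. In particular, a perfect central extension of $\SL_2(\Z/m)$ has trivial kernel.
\end{itemize}

\subsection{Statement of the results}

The matrix $\sigma$ has trace $1$, so there is $g_0\in L$ with $p(g_0)\,\sigma\, p(g_0)^{-1}=p(\tau_{\pm1/3})$. The group $\wt\Lambda'=g_0\wt\Lambda g_0^{-1}$ then contains $\tau_{1/3}$. Define
$$A=\wt\Lambda/\langle\tau_3\rangle,\qquad B=\wt\Lambda'/\langle\tau_4\rangle .$$
The class of $\tau_{1/2}$ in $A$ and the class of $\tau_{2/3}$ in $B$ both have order $6$. We identify them, call the resulting element $c$, and set
$$C=\langle c\rangle\cong\Z/6,\qquad G=A*_CB .$$

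\begin{theo}\label{theo.group}
The group $G$ is infinite and finitely presented, and it has no finite quotients. For $n=1$ and for every $n\geq3$ it acts faithfully on $\S^n$ by real-analytic diffeomorphisms, and for $n=1$ the action can be chosen minimal and orientation preserving. Every $C^1$ action of $G$ on $\S^2$ is trivial.
\end{theo}

\begin{theo}\label{theo.foliation}
For every $n\geq5$ there is a closed real-analytic $n$-manifold with no nontrivial finite cover that carries a real-analytic codimension one foliation. All leaves of this foliation are dense, and all but countably many are simply connected.

For $n\leq4$, every closed $n$-manifold with a real-analytic codimension one foliation has a nontrivial finite cover.
\end{theo}

\begin{rema}
The group $G$ is not simple. It is an amalgam over a finite subgroup, and such amalgams have many infinite quotients \cite{DGO}. We do not know whether $\Diff^\omega(\S^1)$ contains an infinite finitely presented simple group.
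\end{rema}

\subsection{One rotation in two roles}

Here is the mechanism on the circle. The groups $A$ and $B$ act on the three-fold and the four-fold cover of the projective line. We identify both covers with $\S^1$ so that $c$ acts as the rotation by one sixth of a turn.

The rotation $c^2$ of order three is a deck transformation for $A$, and it is hidden in $A$. For $B$ it lifts an elliptic matrix whose conjugates generate $\Lambda$. For the rotation $c^3$ of order two the roles are reversed. Hence every finite quotient of $G$ kills both rotations, and then kills everything.

This gives an analytic action of $G$, but the two factors may satisfy extra relations, and then we would not know that the image is finitely presented. So we replace $B$ by $hBh^{-1}$, where $h$ commutes with $c$. Conjugating by a map that commutes with a periodic rotation is the basic step of the Anosov--Katok method \cite{AK}. Here one generic conjugacy is enough to remove all extra relations.

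On higher-dimensional spheres there are no covers to pass to. We let $\SL_2(\R)$ act on one complex coordinate, and we rotate a second one by an angle that depends analytically on the first. Twists of this form were used on spheres in \cite{FK}; in our case the angle is a cocycle. The two factors use the two coordinates in opposite order.

\section{Proof of Theorem \ref{theo.group}}

\subsection{Reduction to three propositions}

The first proposition is algebraic.

\begin{prop}\label{prop.hidden}
The group $\wt\Lambda$ is perfect, and $\tau_2$ is hidden in $\wt\Lambda$. Moreover, the normal closure of $c$ in $A$ is $A$, and the normal closure of $c$ in $B$ is $B$.
\end{prop}

The second gives matching actions of the two factors.

\begin{prop}\label{prop.actions}
Let $n=1$ or $n\geq3$. There are faithful, orientation preserving, real-analytic actions of $A$ and $B$ on $\S^n$ in which $c$ acts by the same element of $\mathrm{SO}(n+1)$. For $n=1$ the action of $A$ is minimal.
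\end{prop}

The third holds for arbitrary groups.

\begin{prop}\label{prop.generic}
Let $n\geq 1$, let $C\subset\mathrm{SO}(n+1)$ be a finite group, and let $A,B$ be countable subgroups of $\Diff^\omega(\S^n)$ that contain $C$. There is an orientation preserving $h\in\Diff^\omega(\S^n)$ commuting with $C$ such that the homomorphism
$$A*_CB\to\Diff^\omega(\S^n),\qquad a\mapsto a,\quad b\mapsto hbh^{-1}\qquad(a\in A,\ b\in B),$$
is injective.
\end{prop}

\begin{proof}[Proof of Theorem \ref{theo.group}]
By (F1), the central extension $\wt\Lambda$ of $\Lambda$ by $\Z$ is finitely presented. Hence so are $A$, $B$ and their amalgam $G$ over a finite group. The group $G$ is infinite because $A$ is.

The class of $\tau_2$ is $c^4$ in $A$ and $c^3$ in $B$. Since $\tau_2$ is central in $L$, Proposition \ref{prop.hidden} shows that it is hidden in $\wt\Lambda'$ as well as in $\wt\Lambda$. So $c^4$ and $c^3$ are hidden in $G$, and so is $c$. By the same proposition the normal closure of $c$ in $G$ contains $A$ and $B$. Thus $G$ has no finite quotients.

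Propositions \ref{prop.actions} and \ref{prop.generic} give the faithful actions on $\S^n$ for $n=1$ and $n\geq 3$. For $n=1$ the action is minimal because that of $A$ is.

Finally let $G$ act on $\S^2$ by $C^1$ diffeomorphisms. The action preserves orientation, since $G$ has no subgroup of index two. Let $f$ be the diffeomorphism by which $c^4$ acts, and suppose that $f\neq{\rm Id}$. A nontrivial periodic orientation preserving homeomorphism of $\S^2$ has exactly two fixed points \cite{CK}. The group $A$ centralizes $c^4$ and is perfect, so it fixes both of them. Let $x$ be one of these points. The derivative at $x$ is a linear representation of the finitely generated group $A$, and therefore $Df(x)={\rm Id}$.

In a chart centered at $x$, the map $\phi=({\rm Id}+f+f^2)/3$ satisfies $\phi\circ f=\phi$ and $D\phi(0)={\rm Id}$. Hence $f={\rm Id}$ near $x$, a contradiction. So $c^4$ acts trivially. The same argument, applied to the central involution $c^3$ of $B$, shows that $c^3$ acts trivially. Then $c$ acts trivially, and so does its normal closure $G$.
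\end{proof}

It remains to prove the three propositions.

\subsection{Finite quotients of the lifted group}

For real $r$, let $r\mapsto\tilde u_\pm(r)$ be the one-parameter subgroups of $L$ that cover $r\mapsto u_\pm(r)$.

\begin{lemm}\label{lemm.perfect}
The elements $\tilde u_\pm(r)$, $r\in\Z[1/6]$, generate $\wt\Lambda$, and each of them is a commutator in $\wt\Lambda$.
\end{lemm}

\begin{proof}
The path
$$t\mapsto u_+(t)u_-(-t)u_+(t)=\begin{pmatrix}1-t^2&2t-t^3\\-t&1-t^2\end{pmatrix},\qquad t\in[0,1],$$
joins the identity to $J$, and so does the path $t\mapsto p(\tau_{t/2})$. The first columns of both paths stay in the closed fourth quadrant. The first column map $\SL_2(\R)\to\R^2\setminus\{0\}$ is a homotopy equivalence, so the two paths are homotopic with fixed endpoints. Therefore
$$\tilde u_+(1)\,\tilde u_-(-1)\,\tilde u_+(1)=\tau_{1/2}.$$
The subgroup generated by the $\tilde u_\pm(r)$ thus contains $\ker p=\langle\tau_2\rangle$. It maps onto $\Lambda$, so it is $\wt\Lambda$.

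Let $\tilde d\in\wt\Lambda$ be a lift of $d$. The one-parameter subgroups $r\mapsto\tilde d^{\pm1}\tilde u_\pm(r)\tilde d^{\mp1}$ and $r\mapsto\tilde u_\pm(4r)$ have the same projection, so they coincide. Hence
$$\tilde u_\pm(3r)=\tilde d^{\pm1}\,\tilde u_\pm(r)\,\tilde d^{\mp1}\,\tilde u_\pm(r)^{-1}.$$
Since $3$ is invertible in $\Z[1/6]$, the lemma follows.
\end{proof}

\begin{lemm}\label{lemm.normal}
The normal closure in $\Lambda$ of either $J$ or $\sigma^2$ is $\Lambda$.
\end{lemm}

\begin{proof}
We have $Ju_+(r)J^{-1}=u_-(-r)$. So a quotient of $\Lambda$ in which $J=1$ is generated by the images of the $u_+(r)$, and it is abelian. It is perfect by Lemma \ref{lemm.perfect}, hence trivial.

Now consider a quotient in which $\sigma^2=1$. In $\Lambda$ we have $\sigma^3=J^2=-I$. In the quotient we get $\sigma=J^2$ and $u_+(1)=J\sigma=J^3$. Then $u_+(4)=J^{12}=1$, so $u_+(1)=d^{-1}u_+(4)d=1$. Thus $J^3=J^4=1$, which gives $J=1$, and the quotient is trivial.
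\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.hidden}]
The group $\wt\Lambda$ is perfect by Lemma \ref{lemm.perfect}.

Let $\varphi:\wt\Lambda\to Q$ be a surjection onto a finite group, and let $Z$ be the central subgroup generated by $\varphi(\tau_2)$. Then $Q/Z$ is a quotient of $\Lambda$. By (F2) it is a quotient of $\SL_2(\Z/m)$ for some $m$ prime to $6$. Let $E$ be the image of the homomorphism
$$\wt\Lambda\to\SL_2(\Z/m)\times Q,\qquad g\mapsto\big(p(g)\bmod m,\ \varphi(g)\big).$$
The first projection maps $E$ onto $\SL_2(\Z/m)$. Its kernel is contained in $\{1\}\times Z$ by the choice of $m$, and it contains $(1,\varphi(\tau_2))$. So $E$ is a central extension of $\SL_2(\Z/m)$ by $Z$. It is perfect, being a quotient of $\wt\Lambda$. By (F3) the group $Z$ is trivial, which proves that $\tau_2$ is hidden.

The quotient of $A$ by the normal closure of $c$ is a quotient of $\wt\Lambda$ in which $\tau_{1/2}=1$. There $\tau_2=1$ too, so it is a quotient of $\Lambda$ in which $J=1$. Likewise $\tau_{2/3}=1$ implies $\tau_2=1$. So, after conjugating by $g_0^{-1}$, the quotient of $B$ by the normal closure of $c$ is a quotient of $\Lambda$ in which $\sigma^2=1$. Both quotients are trivial by Lemma \ref{lemm.normal}.
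\end{proof}

\subsection{A family of twisted actions}\label{sec.actions}

The Cayley transform identifies $\SL_2(\R)$ with the group of matrices $\left(\begin{smallmatrix}\alpha&\beta\\ \bar\beta&\bar\alpha\end{smallmatrix}\right)$, $|\alpha|^2-|\beta|^2=1$. Under this identification $p(\tau_t)$ has $\alpha=e^{\pi it}$ and $\beta=0$. For $g\in L$ and $|z|\leq1$ write, with $\alpha,\beta$ the entries of $p(g)$,
$$j(g,z)=\bar\beta z+\bar\alpha,\qquad g\cdot z=\frac{\alpha z+\beta}{j(g,z)}.$$
The function $j(g,\cdot)$ has no zero on a disc of radius larger than $1$, and
\begin{equation}\label{eq.j}
j(gg',z)=j(g,g'\cdot z)\,j(g',z),\qquad 1-|g\cdot z|^2=\frac{1-|z|^2}{|j(g,z)|^2}.
\end{equation}
The product of $L$ and the closed disc is simply connected. So there is a unique continuous real function $\theta$ on it with $j=|j|e^{-\pi i\theta}$ and $\theta(1,z)=0$. For each $g$ it extends analytically in $z$ to a neighborhood of the closed disc. By connectedness,
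\begin{equation}\label{eq.theta}
\theta(gg',z)=\theta(g,g'\cdot z)+\theta(g',z),\qquad \theta(\tau_t,z)=t.
\end{equation}
For $|z|=1$ we have $\alpha z+\beta=z\,\overline{j(g,z)}$, and hence
\begin{equation}\label{eq.boundary}
g\cdot z=z\,e^{2\pi i\theta(g,z)}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop.actions}]
Let first $n=1$. For an integer $k\geq 1$ and $\zeta\in\S^1\subset\C$ put
$$\Phi_k(g)(\zeta)=\zeta\,\exp\big(2\pi i\,\theta(g,\zeta^k)/k\big).$$
By \eqref{eq.boundary} we have $(\Phi_k(g)\zeta)^k=g\cdot\zeta^k$. With \eqref{eq.theta}, this shows that $\Phi_k$ is an action of $L$ by analytic diffeomorphisms. It preserves orientation because $L$ is connected. An element of its kernel acts trivially on the circle $|z|=1$, so it is some $\tau_m$ with $m\in\Z$. Since $\Phi_k(\tau_t)$ is multiplication by $e^{2\pi it/k}$, the kernel is $\langle\tau_k\rangle$.

Thus $\Phi_3$ gives a faithful action of $A$, and $\Phi_4$ a faithful action of $B$. In both, $c$ acts as multiplication by $e^{2\pi i/6}$.

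The group $\Lambda$ acts minimally on the projective line: it contains a dense group of translations, and $J$ sends $\infty$ to $0$. The orbits of $A$ are the full preimages of the orbits of $\Lambda$ under $\zeta\mapsto\zeta^3$, because $\Phi_3(\tau_1)$ generates the deck group. So $A$ acts minimally.

Now let $n\geq3$, and view $\S^n$ as the unit sphere of $\C\times\C\times\R^{n-3}$. For $s\in\R$ put
$$\Psi_s(g)(z_1,z_2,v)=\left(g\cdot z_1,\ \frac{e^{2\pi is\theta(g,z_1)}z_2}{|j(g,z_1)|},\ \frac{v}{|j(g,z_1)|}\right).$$
This map is real-analytic near $\S^n$. By \eqref{eq.j} and \eqref{eq.theta} it preserves $\S^n$, and $\Psi_s$ is an action of $L$. Moreover
$$\Psi_s(\tau_t)(z_1,z_2,v)=(e^{2\pi it}z_1,\ e^{2\pi ist}z_2,\ v).$$
As before, the kernel of $\Psi_s$ consists of the $\tau_m$ with $m\in\Z$ and $sm\in\Z$.

Let $\iota$ be the involution that exchanges $z_1$ and $z_2$. Then $\Psi_{4/3}$ gives a faithful action of $A$, and $\iota\,\Psi_{3/4}\,\iota$ gives a faithful action of $B$. Both $\Psi_{4/3}(\tau_{1/2})$ and $\iota\,\Psi_{3/4}(\tau_{2/3})\,\iota$ are equal to the rotation
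$$(z_1,z_2,v)\mapsto(-z_1,\ e^{4\pi i/3}z_2,\ v).\qedhere$$
\end{proof}

\subsection{The choice of the conjugacy}

In this section $A$, $B$ and $C$ are the groups of Proposition \ref{prop.generic}. The proof is an equivariant and analytic version of the classical argument that a generic pair of circle homeomorphisms generates a free group; see \cite{Ghys}.

Every element of $A*_CB$ is conjugate either to an element of $A\cup B$ or to a word
\begin{equation}\label{eq.word}
W=a_mb_m\cdots a_1b_1,\qquad m\geq1,\quad a_i\in A\setminus C,\quad b_i\in B\setminus C.
\end{equation}
For a diffeomorphism $h$ that commutes with $C$, put
$$W_h=a_m\,(hb_mh^{-1})\cdots a_1\,(hb_1h^{-1}).$$
We must find one analytic $h$ with $W_h\neq{\rm Id}$ for all the words \eqref{eq.word}. We first treat a single word, allowing $h$ to be merely smooth.

\begin{lemm}\label{lemm.smooth}
For every word \eqref{eq.word} there are smooth diffeomorphisms $h$ that commute with $C$, are arbitrarily $C^1$ close to the identity, and satisfy $W_h\neq{\rm Id}$.
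\end{lemm}

\begin{proof}
Let $\Omega\subset\S^n$ be the open dense set of points with trivial stabilizer in $C$. We use two elementary facts.

\begin{itemize}
\item[(a)] If $f\in\Diff^\omega(\S^n)\setminus C$ and $F$ is a finite set, then the points $x$ with $f(x)\in\Omega\setminus(F\cup Cx)$ are dense. Indeed, for each $\gamma\in C$ the closed set $\{f=\gamma\}$ has empty interior, by analytic continuation.
\item[(b)] Let $x\in\Omega$ and let $F$ be a finite set disjoint from $Cx$. For $x^*$ close to $x$ there is a smooth diffeomorphism $\kappa$ that commutes with $C$, fixes $F$ pointwise and sends $x$ to $x^*$, with $\kappa\to{\rm Id}$ in $C^1$ as $x^*\to x$. To get it, move $x$ inside a small ball that is disjoint from $F$'s orbit and from its own translates, and repeat the motion in the translates.
\end{itemize}

Given $h$ commuting with $C$ and a point $x_0$, define
$$x_{2i-1}=hb_ih^{-1}(x_{2i-2}),\qquad x_{2i}=a_i(x_{2i-1}),\qquad y_l=h^{-1}(x_l).$$
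Thus $y_{2i-1}=b_i(y_{2i-2})$ and $x_{2m}=W_h(x_0)$. If another diffeomorphism $h'$ satisfies $h'(y_l)=x_l$ for all $l\leq k$, then it defines the same points $x_0,\ldots,x_k$. For odd $k$ it also defines the same $x_{k+1}$.

Call $(h,x_0)$ \emph{$k$-good} if $x_0,\ldots,x_k$ belong to $\Omega$ and lie in distinct $C$-orbits. The same is then true of $y_0,\ldots,y_k$. The pair $({\rm Id},x_0)$ is $0$-good for any $x_0\in\Omega$. We show that, for $k<2m$, a $k$-good pair can be made $(k+1)$-good by an arbitrarily $C^1$ small change of $h$. This proves the lemma, since a $2m$-good pair has $W_h(x_0)\neq x_0$.

Suppose that $k=2i-2$. By (a), choose $y^*$ close to $y_k$ with
$$b_i(y^*)\in\Omega\setminus(Cy_0\cup\dots\cup Cy_{k-1}\cup Cy^*).$$
By (b), choose $\kappa$ that sends $y_k$ to $y^*$ and fixes $y_0,\ldots,y_{k-1}$. Put $h'=h\kappa^{-1}$. The points $x_0,\ldots,x_k$ are unchanged, and their preimages under $h'$ are $y_0,\ldots,y_{k-1},y^*$. The next point is $h'(b_i(y^*))$. As $h'$ commutes with $C$, this point belongs to $\Omega$ and lies in a new $C$-orbit.

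Suppose that $k=2i-1$. By (a), choose $x^*$ close to $x_k$ with
$$a_i(x^*)\in\Omega\setminus(Cx_0\cup\dots\cup Cx_{k-1}\cup Cx^*).$$
Being close to $x_k$, the point $x^*$ belongs to $\Omega\setminus(Cx_0\cup\dots\cup Cx_{k-1})$. By (b), choose $\kappa$ that sends $x_k$ to $x^*$ and fixes $x_0,\ldots,x_{k-1}$. Put $h'=\kappa h$. The points $x_0,\ldots,x_{k-1}$ and $y_0,\ldots,y_k$ are unchanged. The next two points are $x^*$ and $a_i(x^*)$, so $(h',x_0)$ is $(k+1)$-good.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.generic}]
For a smooth map $X:\S^n\to\R^{n+1}$ of small $C^1$ norm put
$$h_X(x)=\frac{x+X(x)}{|x+X(x)|}.$$
Fix $\eps>0$ so small that $h_X$ is an orientation preserving diffeomorphism whenever $\|X\|_{C^1(\S^n)}<\eps$.

Let $\cE$ be the space of entire maps $\C^{n+1}\to\C^{n+1}$ that preserve $\R^{n+1}$ and commute with $C$. With the topology of uniform convergence on compact sets it is a real Fr\'echet space. The set
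$$\cU=\{X\in\cE:\ \|X\|_{C^1(\S^n)}<\eps\}$$
is open and convex. For $X\in\cU$ the diffeomorphism $h_X$ is analytic and commutes with $C$.

Fix a word $W$ as in \eqref{eq.word}, and let $\cU_W$ be the set of $X\in\cU$ with $W_{h_X}\neq{\rm Id}$. This set is open. We show that it is dense in $\cU$.

It is not empty. Lemma \ref{lemm.smooth} gives a smooth $h$ commuting with $C$ and a point $x$ with $W_h(x)\neq x$. We may assume that the map $Y=h-{\rm Id}$, from $\S^n$ to $\R^{n+1}$, has $C^1$ norm less than $\eps$. Note that $h=h_Y$. Approximate $Y$ in $C^1(\S^n)$ by a real polynomial map $P$, and put
$$X_1=\frac{1}{|C|}\sum_{\gamma\in C}\gamma^{-1}\circ P\circ\gamma .$$
If the approximation is close enough, then $X_1\in\cU$ and $W_{h_{X_1}}(x)\neq x$.

Now take any $X_0\in\cU$ and put $X_t=(1-t)X_0+tX_1$. The map $(t,y)\mapsto h_{X_t}(y)$ is analytic near $[0,1]\times\S^n$. By the inverse function theorem, so is $(t,y)\mapsto h_{X_t}^{-1}(y)$. Hence the function
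$$t\mapsto|W_{h_{X_t}}(x)-x|^2$$
is analytic on $[0,1]$. It does not vanish at $t=1$, so it has finitely many zeros. Thus $X_t\in\cU_W$ for all small $t>0$, and $\cU_W$ is dense.

There are countably many words. By Baire's theorem some $X$ belongs to all the sets $\cU_W$, and $h=h_X$ has the required property.
\end{proof}

This completes the proof of Theorem \ref{theo.group}.

\section{Proof of Theorem \ref{theo.foliation}}

\subsection{The examples}

Identify $\S^1$ with $\R/\Z$, and regard $G$ as a subgroup of $\Diff^\omega(\R/\Z)$ by the action constructed above. Let $\wt G$ be the group of all lifts to $\R$ of elements of $G$. It is an extension of $G$ by the central subgroup generated by the translation $T(x)=x+1$.

\begin{lemm}\label{lemm.lift}
The group $\wt G$ has no finite quotients.
\end{lemm}

\begin{proof}
The action $\Phi_3$ of Section \ref{sec.actions} lifts to the action
$$x\mapsto x+\tfrac13\,\theta(g,e^{6\pi ix})$$
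of $L$ on $\R$. Restricting it gives a homomorphism $\wt\Lambda\to\wt G$ that sends $\tau_2$ to the translation by $2/3$. So this translation is hidden in $\wt G$, and so is its cube $T^2$.

In the same way, $\Phi_4$ lifts to an action of $L$ in which $\tau_4$ acts as $T$. Conjugating by a lift of $h$, which commutes with $T$, we get a homomorphism $\wt\Lambda'\to\wt G$ that sends $\tau_4=\tau_2^2$ to $T$. So $T$ itself is hidden. Every finite quotient of $\wt G$ is therefore a quotient of $G$, and it is trivial.
\end{proof}

Let $n\geq5$. Since $G$ is finitely presented and $n-1\geq4$, there is a closed smooth $(n-1)$-manifold $N$ with fundamental group $G$. Give $N$ a compatible real-analytic structure, let $\wt N$ be its universal cover, and put
$$M=(\wt N\times\R/\Z)/G,$$
where $G$ acts diagonally. This is a closed real-analytic $n$-manifold. The submanifolds $\wt N\times\{x\}$ project to the leaves of a real-analytic codimension one foliation.

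The leaves are dense because $G$ acts minimally on the circle. The fundamental group of the leaf defined by $x$ is the stabilizer of $x$ in $G$. The action is faithful and analytic, so each nontrivial element of $G$ has finitely many fixed points. Hence all but countably many leaves are simply connected.

Finally, $M$ is the quotient of the simply connected manifold $\wt N\times\R$ by the diagonal action of $\wt G$, which is free and properly discontinuous. So $\pi_1(M)\cong\wt G$. By Lemma \ref{lemm.lift} this group has no proper subgroup of finite index, and $M$ has no nontrivial finite cover.

\subsection{Dimensions at most four}

Let $M$ be a closed manifold of dimension $n\leq4$ with a real-analytic codimension one foliation, and suppose that $M$ has no nontrivial finite cover. Then $b_1(M)=0$, which excludes $n=1$. Since $M$ has no double cover, it is orientable and the foliation is co-orientable. A transverse vector field shows that $\chi(M)=0$.

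For $n=2$ we have $\chi(M)=2-b_1(M)=2$. For $n=4$, Poincar\'e duality gives $\chi(M)=2+b_2(M)>0$. Both cases are contradictory.

For $n=3$, the group $\pi_1(M)$ is infinite by Haefliger's theorem \cite{Haefliger}. It is residually finite by Hempel's theorem \cite{Hempel} and geometrization; see \cite{AFW}. So it has a proper subgroup of finite index, again a contradiction. This proves Theorem \ref{theo.foliation}. \qed

\begin{thebibliography}{99}

\bibitem{AK} D. V. Anosov and A. B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, \emph{Trans. Moscow Math. Soc.} 23 (1970), 1--35.

\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem{Beyl} F. R. Beyl, The Schur multiplicator of $\SL(2,\Z/m\Z)$ and the congruence subgroup property, \emph{Math. Z.} 191 (1986), 23--42.

\bibitem{BS} A. Borel and J.-P. Serre, Cohomologie d'immeubles et de groupes $S$-arithm\'etiques, \emph{Topology} 15 (1976), 211--232.

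\bibitem{Bridson} M. R. Bridson, Controlled embeddings into groups that have no non-trivial finite quotients, \emph{Geom. Topol. Monogr.} 1 (1998), 99--116.

\bibitem{CD} D. Cerveau and J. D\'eserti, Algebraic properties of the group of germs of diffeomorphisms, arXiv:2206.09652.

\bibitem{CK} A. Constantin and B. Kolev, The theorem of Ker\'ekj\'art\'o on periodic homeomorphisms of the disc and the sphere, \emph{Enseign. Math.} 40 (1994), 193--204.

\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, \emph{Mem. Amer. Math. Soc.} 245 (2017), no. 1156.

\bibitem{Deligne} P. Deligne, Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques, \emph{C. R. Acad. Sci. Paris S\'er. A} 287 (1978), 203--208.

\bibitem{FK} B. Fayad and A. Katok, Analytic uniquely ergodic volume-preserving maps on odd spheres, \emph{Comment. Math. Helv.} 89 (2014), 963--977.

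\bibitem{Fisher} D. Fisher, Groups acting on manifolds: around the Zimmer program, arXiv:0809.4849.

\bibitem{Ghys} \'E. Ghys, Groups acting on the circle, \emph{Enseign. Math.} 47 (2001), 329--407.

\bibitem{GS} \'E. Ghys and V. Sergiescu, Sur un groupe remarquable de diff\'eomorphismes du cercle, \emph{Comment. Math. Helv.} 62 (1987), 185--239.

\bibitem{Haefliger} A. Haefliger, Structures feuillet\'ees et cohomologie \`a valeur dans un faisceau de groupo\"{\i}des, \emph{Comment. Math. Helv.} 32 (1958), 248--329.

\bibitem{Hempel} J. Hempel, Residual finiteness for 3-manifolds, in \emph{Combinatorial group theory and topology}, Ann. of Math. Stud. 111, 1987, 379--396.

\bibitem{Higman} G. Higman, A finitely generated infinite simple group, \emph{J. London Math. Soc.} 26 (1951), 61--64.

\bibitem{Hill} R. Hill, Non-residually finite extensions of arithmetic groups, arXiv:1807.11449.

\bibitem{Malcev} A. I. Malcev, On isomorphic matrix representations of infinite groups, \emph{Mat. Sbornik} 8 (1940), 405--422.

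\bibitem{NY} S. Nariman and M. Yazdi, Problem list on foliations and diffeomorphism groups, arXiv:2503.18274.

\bibitem{Navas-book} A. Navas, \emph{Groups of circle diffeomorphisms}, University of Chicago Press, 2011.

\bibitem{Navas-list} A. Navas, Group actions on 1-manifolds: a list of very concrete open questions, arXiv:1712.06462.

\bibitem{Serre} J.-P. Serre, Le probl\`eme des groupes de congruence pour $\SL_2$, \emph{Ann. of Math.} 92 (1970), 489--527.

\bibitem{Thurston} W. P. Thurston, Existence of codimension-one foliations, \emph{Ann. of Math.} 104 (1976), 249--268.

\bibitem{Wise} D. T. Wise, \emph{Non-positively curved squared complexes, aperiodic tilings, and non-residually finite groups}, Ph.D. thesis, Princeton University, 1996.

\end{thebibliography}

\end{document}
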